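\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem*{Th}{Theorem}
\newtheorem*{Cr1}{Corollary 1}
\newtheorem*{Cr2}{Corollary 2}
\newtheorem*{Proposition}{Proposition}
\newtheorem*{LemA}{Lemma A}
\newtheorem{Lem}{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\eq}[1]{\overset{#1}{=}}

\begin{document}

\title{On Higman embeddings in the class of groups of odd exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group is a subgroup of a finitely presented
group of odd exponent if and only if it is recursively presented and has odd
exponent. Finite presentability is understood in the class of all groups, so
that the identity $x^N\equiv 1$ follows from finitely many defining relations.
More precisely, there is an odd $N_0$ such that, for every odd multiple $N$ of
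$N_0$, every recursively presented group of exponent $N$ embeds in a
2-generator finitely presented group of the same exponent. In particular, a
finitely presented group of finite exponent can have unsolvable word problem.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, Ivanov's theorem \cite{I02b} on HNN-extensions of groups of
large odd exponent is used as the first step toward a Higman embedding theorem
for such groups.

A group has {\em exponent} $n$ if it satisfies the identity $x^n\equiv 1$. It
is {\em recursively presented} if it can be given by countably many generators
and a recursively enumerable set of relations. Higman \cite{H61} used
HNN-extensions to embed every recursively presented group in a finitely
presented one. For groups of finite exponent one can ask for two analogs of
this theorem. In the weaker one, the larger group is finitely presented in the
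Burnside variety, that is, the identity is granted in addition to finitely many
relations. This problem of Ivanov was solved for large odd exponents by
Ol'shanskii \cite{O19}. In the stronger one, the larger group must have finite
exponent and be finitely presented in the ordinary sense. Our main result is
the stronger analog for odd exponents.

\begin{Th}
There is an odd integer $N_0$ such that, for every odd multiple $N$ of $N_0$,
every recursively presented group of exponent $N$ embeds in a $2$-generator
finitely presented group of exponent $N$.
\end{Th}

\begin{Cr1}
A finitely generated group embeds in a finitely presented group of odd exponent
if and only if it is recursively presented and has odd exponent.
\end{Cr1}

\begin{Cr2}
For every $N$ as in Theorem there is a $2$-generator finitely presented group
of exponent $N$ that contains all recursively presented groups of exponent $N$.
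Its word problem is unsolvable.
\end{Cr2}

Call a finite tuple $a$ of elements of a group $H$ {\em certified} in $H$ if it
is part of a finite tuple in $H$ that satisfies finitely many relations from
which all relations among the elements of $a$ follow. The next statement is
derived in Sect.~4 from the theorems of \cite{I02b} and \cite{O19}.

\begin{Proposition}
Let $n$ be a sufficiently large odd integer and $P$ a recursively presented
group of exponent $n$ generated by a finite tuple $a$. Then there is a group
$J$ of exponent $n^2$ such that $a$, regarded as a tuple of constant functions,
is certified in the unrestricted wreath product $P\wr J=P^J\rtimes J$.
\end{Proposition}

The plan is as follows. For every word $u$ in two generators we draw a disc
whose boundary expresses the relation $u^N=1$ and whose inner edges carry new
letters. The faces of all these discs are distributed among finitely many
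recursively presented groups, to which Proposition is applied. Then all
generators are equated to long words in the two original ones. The resulting
group is finitely presented and has exponent $N$, and the problem is to show
that it does not collapse. Since finitely many short relations imply all the
others, the usual intermediate groups of rank $i$ are not available. We assign
costs to relators and work with balls in which equality is defined by diagrams
of bounded cost. We use Ol'shanskii's theory of A-maps \cite[Ch.~5]{O89}. Our
lemmas on periodic words follow the pattern of \cite[\S\S18--19]{O89}, and the
subgroups in Lemma 3 play the role of Ivanov's subgroups $\mathcal F(A)$
\cite{I02b}.

Recall that Ol'shanskii and Sapir \cite{OS02} embedded free Burnside groups in
finitely presented extensions of groups of exponent $n$ by an infinite cyclic
group, see also \cite{I02a}, \cite{I05}. An infinite finitely presented periodic
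group was recently constructed in \cite{OAI26}, with no bound on the orders of
its elements. Our method does not cover even exponents. Since our $N_0$ is a
cube, it also does not preserve prime exponents.

\section{Constructing the presentations}

Fix parameters $\alpha\gg\beta\gg\gamma\gg\e\gg\zeta$ as in \cite[Ch.~5]{O89},
with $\alpha<10^{-6}$, and write $n_0$ for the parameter called $n$ there. The
letter $C$ denotes constants that depend only on these parameters. Then choose
integers $w$, $M$ and an odd $n$, each sufficiently large compared with
everything before it. Put $N_0=n^3$. Let $N$ be an odd multiple of $N_0$ and let
$$
G=\langle\, g_1,g_2,\dots\ \|\ r_1,r_2,\dots\,\rangle
$$
be a recursively presented group of exponent $N$, with cyclically reduced $r_j$.

Let $X=\{x_1,\dots,x_{16}\}$, $b_1=x_1\dots x_8$ and $b_2=x_9\dots x_{16}$.
Words in $b_1,b_2$ are regarded as words in $X$. Fix a recursive sequence
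$W_1,W_2,\dots$ of positive words in $b_1,b_2$ such that $|W_j|\ge w^5$, no
$W_j$ contains a 20th power, and a word occurring at two different places, in
$W_j$ and in $W_k$, is shorter than $\min(|W_j|,|W_k|)/w$. For example, take for
$W_j$ a product of $10w$ words $b_1^4b_2Ub_2$, where the $U$ are distinct long
cube-free words of one length, and this length grows with $j$.

\smallskip
{\em Discs.} Let $\omega$ run over a recursive list consisting of the words
$u^N$, where $u$ is a nonempty cyclically reduced word in $b_1,b_2$, and the
nonempty cyclically reduced forms of the words $r_j(W_2^{-1},W_4^{-1},\dots)$.
For every $\omega$ choose recursively a word $s$ in $b_1,b_2$ such that
$|s|>2^{(N|\omega|)^9}$ and
$$
v=\omega\, s\, b_1^N s^{-1}
$$
is cyclically reduced. Let $|v|=4m$. Divide the surface of the cube $[0,m]^3$,
with its bottom removed, into unit squares. Join the centres of adjacent squares
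by edges. Also join the centre of every square in the lowest row to the midpoint
of its lower side by an edge, called a {\em spoke}. All these edges are called
{\em inner}. The spokes cut the rim into $4m$ {\em boundary} edges, on which we
write $v$. We obtain a disc $\Theta$ whose faces are quadrangles, except for
four triangles. Boundary edges have length $1$, spokes have length $2w$, and the
other edges have length $w$. Let $|\Theta|$ be the total length of all edges.

\begin{enumerate}
\item[($\Theta$1)] An inner path between two vertices at distance $d$ along the
boundary has length at least $wd/2$.
\item[($\Theta$2)] Let $D$ be a face or the union of two faces with a common
edge. The graph $D$ has diameter at most $3w+2$. A simple path that joins two
vertices of $D$ and has no edges in $D$ is longer than their distance in $D$ by
at least $w-2$.
\end{enumerate}
For ($\Theta$1), project the path to the bottom of the cube. In ($\Theta$2) only
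paths shorter than $4w$ matter. Two adjacent sides of the cube unfold to a
square grid. Leaving a rectangle of this grid takes two extra edges, or at least
one if the path passes through the third side at a corner. The few cases in
which $D$ contains a triangle or the path uses a spoke are checked directly.

Paint every boundary face with its letter from $X$. Paint the other faces, one
after another, with 100 further paints so that two faces meeting a common face
always get different paints. The {\em type} of a boundary face is its letter.
The type of any other face is its paint together with the set of paints of the
faces that share an edge with it. A pair $c=\{\tau,\tau'\}$ of distinct types is
a {\em color} if each of $\tau,\tau'$ that is not a letter lists the paint of the
other. There are finitely many types and colors, and we have the following.
\begin{enumerate}
\item[($\Theta$3)] Two faces with a common vertex have different types. These
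types form a color if and only if the faces have a common edge.
\end{enumerate}
Every inner edge receives the color formed by the types of its two faces.

For every color $c$ let $L_c$ be a copy of the free Burnside group $B(2,n)$. It
contains a recursive set of words that freely generate $B(\infty,n)$ \cite{S03}.
We identify the inner edges of color $c$ in all the discs, oriented arbitrarily,
with distinct words of this set. Let $P_\tau$ be the largest group of exponent
$n$ generated by images of the groups $L_c$ with $\tau\in c$, and by the letter
$\tau$ if $\tau\in X$, in which the contours of all faces of type $\tau$ are
trivial. It is finitely generated and recursively presented. By Proposition, its
generators are certified by a finite tuple $S_\tau$ in a group
$P_\tau\wr J_\tau$ of exponent $n^3$. Put $H_\tau=\langle S_\tau\rangle$. We also
put $H_0=G$, where $0$ is an additional type belonging to no color.

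\smallskip
{\em Letters and relators.} Our alphabet consists of $X$, the inner edges of all
discs, an {\em $L$-letter} of length $w^2$ for every nontrivial element of every
$L_c$, and an {\em $H$-letter} of length $w^3$ for every nontrivial element of
every $H_\tau$. A letter of length $k$ is drawn as a path of $k$ edges, and
subwords may begin or end inside letters. An {\em $L_c$-word} is a word in the
$L$-letters of $L_c$ and the inner letters of color $c$. An {\em $H_\tau$-word}
is a product of $H$-letters of $H_\tau$, of $L_c$-words with $\tau\in c$, and of
$\tau^{\pm1}$ if $\tau\in X$. There are five kinds of relators $V$, each with a
{\em cost}. Put $\Lambda=2^{8w^3}$.

\begin{enumerate}
\item[(L)] $L_c$-words equal to $1$ in $L_c$. The cost is $|V|$.
\item[(H)] $H_\tau$-words equal to $1$ in $H_\tau$. The cost is $10|V|+\Lambda$.
\item[(D)] Labels of closed paths in a disc $\Theta$ that are simple inner cycles
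or consist of a simple inner path and a reduced boundary path $\rho$. The cost is
$h^{1+\kappa}+\kappa|\rho|$, where $h$ is the length of the inner part and
$\kappa=\e/(100\ln(2|\Theta|))$.
\item[(W)] Words $aW_a$. Here $a$ is a member of some $S_\tau$ or a generator
$g_j$, written as one letter that is not inner, or as the empty word if it is
trivial. We put $W_{g_j}=W_{2j}$ and use distinct odd indices for the other $a$.
The cost is $|V|$.
\item[(N)] Words $A^N$, where $A$ is a period, as defined below. The cost is
$2^{|V|}$.
\end{enumerate}
The path $\rho$ in (D) and the letter $a$ in (W) form the {\em singular part} of
the relator, and the rest is its {\em regular part}. A regular part never
contains a letter together with its inverse. The cost of a diagram is the sum of
the costs of its cells.

This is the {\em large} presentation. Its {\em sheet groups} are the $H_\tau$ and
its {\em sheet words} are the $H_\tau$-words. For every $\tau\ne0$ there is also
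a {\em small} presentation. Its letters are those of $H_\tau$-words, without the
$H$-letters. Its relators are (L), the contours of faces of type $\tau$, and (N)
with $N$ replaced by $n$. Its sheet groups are the $L_c$ and its sheet words are
the $L_c$-words. Whenever we speak of a small presentation, $N$ means $n$.

\smallskip
{\em Chains and periods.} Let $c=\{\tau,\tau'\}$ be a color and $1\ne l\in L_c$.
A word $E=E_1\dots E_k$ of the large presentation is a {\em chain for $l$} if its
{\em pieces} $E_j$ are alternately $H_\tau$-words and $H_{\tau'}$-words and the
successive conjugates of $l$ by $E_1,\dots,E_k$, computed in $H_\tau$ and
$H_{\tau'}$, all lie in $L_c$. Denote the last of them by $l^E$. A word $f$ is
{\em $A$-fixed} if it is empty or $f=TlT^{-1}$, where $T$ is a prefix of $A$ and
the cyclic shift $A_1=T^{-1}AT$ is a chain both for $l$ and for $l^{A_1}$. In a
small presentation only the empty word is $A$-fixed.

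Suppose that the periods of length less than $i$ are defined. Put
$R=R_i=(Ni)^4$. An {\em $i$-diagram} is a disc diagram of cost at most $2^{R^2}$
in which all N-cells have periods shorter than $i$. We write $U\eq{i}V$ if
$UV^{-1}$ labels the contour of an $i$-diagram. Now go through the words of
length $i$ in some well-order. A word $A$ is declared a {\em period} unless
$T^{-1}AT\eq{i}V$ for some $T,V$ of length at most $Mi$, where $V$ is shorter
than $A$, or is a sheet word, or has the form $B^jf$ with $B$ an earlier period
and $f$ a $B$-fixed word.

Our main technical result is the following.

\begin{LemA}
$(a)$ The groups $L_c$ with $\tau\in c$ embed in $P_\tau$. If $p\in P_\tau$ and
$p^{-1}L_cp\cap L_{c'}\ne\{1\}$, then $c=c'$ and $p\in L_c$. Every word of length
at most $w^3$ that is trivial in $P_\tau$ bounds a diagram of cost less than
$\Lambda$ with only {\rm L}-cells and {\rm D}-cells.

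$(b)$ The group $K$ given by the large presentation has exponent $N$, and $G$
naturally embeds in $K$.
\end{LemA}

\section{Proving Lemma A}

The argument is to be read twice. The first reading, for the small
presentations, gives part (a). In the second reading, for the large
presentation, part (a) may be used. Diagrams are 0-refined as in
\cite[\S11]{O89}. We disregard 0-cells and call adjacent edges {\em common}.
Contiguity submaps, their arcs and degrees are those of \cite[\S14]{O89}.

A graded map is an {\em A-map} if every cell $\Pi$ of rank $k$ satisfies three
conditions. (A1) Its contour is cyclically reduced and $|\p\Pi|\ge n_0k$. (A2)
Subpaths of $\p\Pi$ of length at most $\max(k,2)$ are geodesic. (A3) If a cell is
contiguous to $\Pi$ with degree at least $\e$, then the contiguity arc on $\Pi$
is shorter than $(1+\gamma)k$. A section of the contour is {\em smooth of rank}
$k$ if it satisfies the analogs of (A2) and (A3). We use the following facts
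about a disc A-map $\Gamma$ from \cite{O89}, see also \cite[Sect.~2]{OS02}.

\begin{enumerate}
\item[(F1)] Submaps are A-maps. An arc of a cell is smooth in a submap not
containing this cell. Geodesic sections are smooth (Lemma 15.1).
\item[(F2)] Let $\Pi$ of rank $k$ be contiguous to a section $q$ with degree
$\psi$. The side arcs are shorter than $\zeta n_0k$, and this bound also holds
with a smooth section of rank $k$ in place of $\Pi$. The arc on $q$ is longer
than $(\psi-2\beta)|\p\Pi|$. If $q$ is smooth, then $\psi<\frac12+\alpha$ (Lemmas
15.3, 15.4, 15.8).
\item[(F3)] If $\p\Gamma=qt$ and $q$ is smooth, then $(1-\beta)|q|\le|t|$. Every
cell satisfies $(1-\beta)|\p\Pi|\le|\p\Gamma|$ (Theorem 17.1, Corollary 17.1).
\item[(F4)] If $\Gamma$ has cells and $\p\Gamma$ consists of at most four
sections, then some cell has disjoint contiguity submaps to them, at most one to
each, whose degrees sum to more than $1-\gamma$ (Corollary 16.1).
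\item[(F5)] Let $\p\Gamma=p_1q_1p_2q_2$, where $q_1,q_2$ are smooth, not both
empty, and $|p_1|+|p_2|\le\gamma(|q_1|+|q_2|)$. Then $q_1,q_2$ have a common
edge, or some cell has disjoint contiguity submaps to $q_1$ and $q_2$ whose
degrees sum to more than $1-\beta$ (Lemma 17.2).
\end{enumerate}

\begin{Lem}
Let $\Gamma$ be an A-map with contour $p_1q_1p_2q_2$, where $q_1,q_2$ are smooth
and $q_1$ has rank $k$. For a suitable $C$, every subpath of $q_1$ of length $Ck$
that lies at least $C(|p_1|+|p_2|)$ from the ends of $q_1$ contains a vertex
joined to $q_2$ by a path shorter than $\alpha k$.
\end{Lem}

{\em Proof.} Suppose not. Take a smallest submap that contains the subpath and
is bounded on each side by $p_j$ or by a path shorter than $\alpha k$ from $q_1$
to $q_2$. Then (F5) applies to it. A cell given by (F5) has degree greater than
$0.49$ to $q_1$, so its perimeter is less than $3k$. Hence on either side of this
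cell, or of a common edge, there is a path shorter than $\alpha k$ from $q_1$ to
$q_2$. One of these paths cuts off a smaller submap. \qed
\smallskip

Call a reduced section {\em tight} if all contiguity degrees of cells to it are
less than $0.46$, and {\em very tight} if they are less than $\e$. Let
$|q\setminus t|$ be the number of edges of $q$ that are not common with $t$.

\begin{Lem}
Let $\Gamma$ be an A-map.

$(a)$ Let $\p\Gamma=qt$. If $q$ is tight, then $|q\setminus t|\le7(|t|-|q|)$. In
particular, tight sections are geodesic. If $q$ is very tight, then
$|q\setminus t|\le|t|/100$.

$(b)$ Let $\p\Gamma=p_1qp_2q'$, where $q'$ is smooth. Suppose that $q$ is tight
(and put $|z|=0$), or that $q=azb$, where $a,b$ are very tight and have no common
edges. Then all edges of $q$ and $q'$, except at most $50(|p_1|+|p_2|+|z|)$ on
each, lie on one common subpath in the first case, and on two common subpaths
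contained in $a$ and $b$ in the second.
\end{Lem}

{\em Proof.} (a) Delete any backtracking in $t$. A cell $\Pi$ given by (F4) has
degree greater than $0.54-\gamma$ to $t$. Remove it together with its contiguity
submap to $t$. By (F2), $t$ becomes shorter by at least $0.07|\p\Pi|$ and gets at
most $0.47|\p\Pi|$ new edges. If $q$ is very tight, these numbers can be replaced
by $0.9|\p\Pi|$ and $2\gamma|\p\Pi|$. Repeat until no cells are left. At that
point every edge of $q$ lies on $t$, and both inequalities follow.

(b) Cut $\Gamma$ along the common edges of $q$ and $q'$. Each part has contour
$q_0t_0$, where $q_0$ is a subpath of $q$ and $t_0$ consists of a subpath of $q'$
and possibly of $p_1,p_2$. Let $r$ be the total length of the $p_j$ in $t_0$. By
(F3), $|t_0|\le(1+2\beta)|q_0|+2.1r$. If $q_0$ is tight, then (a) gives
$|q_0|\le r+7(|t_0|-|q_0|)$, whence $|q_0|\le16r$. In particular, such parts with
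$r=0$ are trivial. If $q_0$ meets $z$, then its intersection with $a$, or with
$b$, has length at most $(|q_0|+|t_0|)/100+r+|z|$, whence $|q_0|\le3r+4|z|$. At
most two such $q_0$ are not contained in $z$. Summing up, we get (b). \qed
\smallskip

In a free Burnside group of exponent $n$, centralizers of nontrivial elements
and finite subgroups are cyclic \cite[\S19]{O89}. Hence distinct maximal cyclic
subgroups meet trivially, and each is its own normalizer.

\begin{Lem}
Let $A$ be a word that is not a sheet word. If $A^4$ occurs in a chain for $l$,
then this occurrence contains a cyclic shift $A_1$ of $A$ that is a chain for
$l_1$ and for $l_1^{A_1}$, where $l_1$ is the conjugate of $l$ at the start of
$A_1$.

For any such $A_1,l_1$ there are a subgroup $F\le L_c$ containing $l_1$ and an
element $q\in F$ such that $A_1$ is a chain for all nontrivial elements of $F$ and
acts on $F$ as conjugation by $q$.
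\end{Lem}

{\em Proof.} The word $A$ contains letters that belong only to $H_\tau$ and
letters that belong only to $H_{\tau'}$. These letters determine the ends of the
pieces up to $L_c$-subwords, and moving an end along an $L_c$-subword does not
destroy a chain. So we may cut at the same place in three consecutive periods.
This proves the first claim.

Let $h=\phi j\in H_\tau$, where $\phi\colon J_\tau\to P_\tau$ and $j\in J_\tau$.
Suppose that $h^{-1}lh\in L_{c'}$ for some nontrivial $l\in L_c$. Then
$\phi(y)^{-1}l\phi(y)$ lies in $L_{c'}$ and does not depend on $y$. By Lemma A(a),
\begin{equation}
c'=c\quad\text{and}\quad \phi(y)\in L_c\ \text{ for all } y .
\end{equation}
Thus the elements of $L_c$ that $h$ takes into $L_c$ form the centralizer of the
set $\{\phi(y)\phi(1)^{-1}\}$, and $h$ acts on them as $\phi(1)$. Applying this to
the pieces of $A_1$, we see that the elements for which $A_1$ is a chain,
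together with $1$, form a centralizer $F$ in $L_c$, on which $A_1$ acts as some
$q\in L_c$. So $F=L_c$ or $F$ is maximal cyclic. Since $l_1$ and $q^{-1}l_1q$ lie
in $F$, we have $q\in F$ in both cases. \qed
\smallskip

Thus $A_1q^{-1}$ centralizes $F$. It follows that, for an $A$-fixed word $f$, the
relators (H) imply
\begin{equation}
(A^jf)^k=A^{jk}f',\qquad (A^jf)^N=A^{jN},\qquad fA^N=A^Nf ,
\end{equation}
where $f'$ is $A$-fixed. Powers of $f$ and its conjugates by powers of $A$ are
also equal to $A$-fixed words.

Some sections of the contour of a diagram may be declared {\em movable}. The
label of such a section is either a sheet word, which may be replaced by any word
with the same value in the same sheet group, or a chain for $l$, which may be
replaced by any chain for $l$. A movable section $E$ with $k$ pieces adds
$10|E|+2k\Lambda$ to the cost, a sheet word being one piece. For a small
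presentation it adds $|E|$. An $i$-diagram is {\em minimal} if its cost cannot be
lowered by $1$ or more by passing to another $i$-diagram with the same boundary
label, up to these replacements. Minimal diagrams exist, and their subdiagrams
are minimal.

Lemmas 4--11 are proved by simultaneous induction on $i$.

\begin{Lem}
In a minimal $i$-diagram, the contours of cells are cyclically reduced and
movable sections are reduced. All cells have perimeter at least $3w$, {\rm
L}-cells at least $w^2$, and {\rm H}-cells more than $w^3$. The contour of a {\rm
D}-cell is a simple cycle in its disc. The singular part of a {\rm D}- or {\rm
W}-cell $\Pi$ has length at most $6|\p\Pi|/w$.
\end{Lem}

{\em Proof.} Free cancellation lowers the cost. The bound for L-cells holds
because $B(\infty,n)$ has no nontrivial relations shorter than $n/2$
\cite[\S19]{O89}. A relator (H) of length at most $w^3$ has no $H$-letters and so
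has a cheaper diagram by Lemma A(a).

Let $\Theta$ be a disc of the large presentation with boundary label $v$. We
claim that
\begin{equation}
\text{if $\kappa|v|/2\le2^{R^2}$, then $v$ bounds an $i$-diagram of cost less
than $\kappa|v|/4$.}
\end{equation}
Indeed, $\kappa|v|/2\ge|v|^{1/2}$, so $(N|\omega|)^9\le2(Ni)^8$ and
$|\omega|<i/2$. By Lemmas 6(d) and 7(b) for smaller values of $i$, the words
$\omega=u^N$ and $b_1^N$ bound diagrams of cost at most $2^{22|\omega|}$ and
$2^{176N}$. If $\omega$ comes from a relator of $G$, it has an obvious diagram of
cost at most $2^{22|\omega|}$ made of W-cells and an H-cell. This gives (3).

If the boundary path $\rho$ of a D-cell were longer than $3|v|/4$, we could
shorten it by at least $|v|/2$ at the expense of one diagram for $v$, and the cost
would drop. So $|\rho|\le3|v|/4$, and ($\Theta$1) gives $|\rho|\le6h/w$. \qed

\begin{Lem}
Let $\pi$ be a cell of a minimal $i$-diagram. Let $q$ be a movable section, or the
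contour of another {\rm L}- or {\rm H}-cell, or the regular part of another {\rm
D}- or {\rm W}-cell. Suppose that $q$ and $\p\pi$ have a common subpath $U$ with
$|U|\ge\e|\p\pi|/10$. Then $q$ is not a regular part and $|U|<0.455|\p\pi|$.
Moreover, either $\pi$ is a {\rm D}-cell and $|U|\le10w$, or $\pi$ is an {\rm
L}-cell, $q$ is not on an {\rm L}-cell and $|U|\le2w^2$.
\end{Lem}

{\em Proof.} By ($\Theta$3), a path in a disc whose label is an $H_\tau$-word
lies on one face of type $\tau$.

First let $q$ be regular. Then $U$ contains no 20th power, so $\pi$ is not an
N-cell. If $\pi$ is an L- or H-cell, then $U$ is one letter of $X$ or lies on one
face, and is too short. If one of the cells is a D-cell and the other is a W-cell,
then $U$ lies in the singular part of $\pi$ and is again too short. Two W-cells
would be mirror copies and would cancel, and so would two D-cells of a small
presentation.

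It remains to consider two D-cells of the large presentation. They come from the
same disc. Let $h\ge h'$ be the lengths of their regular parts, so that
$|U|\ge\e h'/10$. Erasing $U$, we get a closed path in this disc with at most two
boundary portions. Split it into simple inner cycles and a closed path with at
most two simple inner arcs. If there is no arc, use (3). If there are two, of
lengths $h_1\le h_2$, join the ends of the first by a boundary path of length at
most $2h_1/w$ to obtain two relators (D). This adds at most $4\kappa h_1/w$ to the
cost, while
$$
(h_1+h_2)^{1+\kappa}-h_1^{1+\kappa}-h_2^{1+\kappa}\ge\kappa h_1/2 .
$$
So the cost $h^{1+\kappa}+h'^{\,1+\kappa}$ is replaced by at most
$(h+h'-2|U|)^{1+\kappa}$. The derivative of $x^{1+\kappa}$ is less than $1+\e/10$
on $[0,2|\Theta|]$. Hence the cost drops by at least $|U|$, a contradiction.

Next let $q$ be on an L-cell, or be movable in a small presentation. Note that an
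$L_c$-subword of an H-cell has length at most $2w^2$. Otherwise, replacing it by
one $L$-letter and adding an L-cell would lower the cost. So $\pi$ is not an
H-cell. It is not an N-cell, as periods are not sheet words, and clearly not a
W-cell. An L-cell could be merged with $q$. If $\pi$ is a D-cell, then $U$ lies in
one inner letter and $|U|\le0.4|\p\pi|$.

Finally, let $q$ be on an H-cell, regarded as one piece, or be movable in the
large presentation. As above, $L_c$-subwords of pieces have length at most $2w^2$.
If there are several pieces, then each contains an $H$-letter. Indeed, otherwise
its value lies in $P_\tau$ and hence in $L_c$, by Lemma A(a). Replacing the piece
by an $L$-letter and adding an H-cell would then cost at most $20w^2+\Lambda$ and
save $2\Lambda$. We go through the possibilities for $\pi$.

If $\pi$ is a W-cell, then $U$ has at most five letters and is too short. If $\pi$
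is an H-cell, then $U$ meets some piece in a path longer than $2w^2$. So $\pi$ has
the type of this piece and can be merged with it. If $\pi$ is an N-cell, then $q$
is a chain. By Lemma 3, we can lead the chain around the other side of $\pi$, which
costs much less than $2^{|\p\pi|}$. Thus these three cases are impossible.

If $\pi$ is an L-cell, then we may move an end of a piece so that $U$ lies in one
piece. Then $|U|\le2w^2$. If $|U|\ge0.455|\p\pi|$, then leading $q$ around $\pi$
lengthens $q$ by at most $0.09|\p\pi|$ and lowers the cost.

Let $\pi$ be a D-cell. Then $U$ meets at most two pieces. By ($\Theta$3), it lies
in a set $D$ as in ($\Theta$2), formed by faces of the types of these pieces. So
$|U|\le10w$. The lengths of simple paths in $D$ exceed multiples of $w$ by at most
$2$. If $U$ were longer than a geodesic of $D$ with the same ends by $d\ge w-2$, we
could replace $U$ in $q$ by this geodesic and insert D-cells of cost at most
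$1.01(d+6w+4)<10d-1$. So $d\le2$. If $\p\pi$ is not contained in $D$, then
($\Theta$2) gives $|U|<0.44|\p\pi|$. If it is contained in $D$, we can lead $q$
around $\pi$, and $|U|<0.455|\p\pi|$ as in the previous case. These changes keep
$q$ a chain, because the common edge of the two faces belongs to $L_c$. \qed
\smallskip

Singular parts need not be geodesic, and we correct this as follows. The {\em
zone} of a D- or W-cell with singular part $\rho$ is the subpath $a\rho b$ of its
contour with $|a|=|b|=10|\rho|$. Treat these cells of a diagram $\D$ one at a
time. Replace the zone by a shortest path $z$ homotopic to it in the current map
with the interior of the cell removed, and incorporate the region $\Omega$ between
the two paths into the cell. Denote the resulting map by $\D^*$. Its submaps have
the form $\Sigma^*$ for subdiagrams $\Sigma$ of $\D$. An N-cell with period $A$
gets rank $|A|$, and any other cell $\Pi$ of $\D^*$ gets rank
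$\lfloor|\p\Pi|/n_0\rfloor$.

An {\em $A$-periodic} word is a subword of a positive power of $A$. The {\em phase}
vertices of a path with such a label are those at which the word $A$ starts.

\begin{Lem}
Let $\D$ be a minimal $i$-diagram.

$(a)$ The map $\D^*$ is an A-map. The contour of a {\rm D}- or {\rm W}-cell $\Pi$
of $\D^*$ consists of a subpath of the original regular part and a new singular
part of length at most $40|\p\Pi|/w$.

$(b)$ Movable sections are tight. In a submap not containing a cell $\Pi$, the arcs
of $\Pi$ are tight if $\Pi$ is an {\rm L}- or {\rm H}-cell, and its regular arcs
are very tight if $\Pi$ is a {\rm D}- or {\rm W}-cell.

$(c)$ Let $A$ be a period with $|A|\le i$. An $A^{\pm1}$-periodic section is smooth
of rank $|A|$, unless the cost can be lowered by $1$ or more by removing a cell
with period $A$ and inserting $A^{\pm N}$ into the section.

$(d)$ The diagram $\D$ has at most $10^{|\p\D|}$ cells, of total cost at most
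$2^{22|\p\D|}$.
\end{Lem}

{\em Proof.} We use induction on the number of cells of $\D$. Let
$\Gamma=\Sigma^*$, where $\Sigma$ is a subdiagram for which (a) and (d) are already
known. Let $q$ be a section of $\p\Gamma$ that lies on a cell $\Pi$ outside
$\Gamma$ or on $\p\D$. In Steps 1, 3 and 4 we also use induction on the number of
cells of $\Gamma$.

{\em Step 1: tightness.} Let $q$ be as in (b), and let a cell $\pi$ of $\Gamma$ be
contiguous to $q$ with degree $\psi\ge\e$. By induction, $q$ is tight in the
contiguity submap. By (F1)--(F3) and Lemma 2(b), $q$ and $\p\pi$ have a common
subpath of length at least $0.99\psi|\p\pi|$. If $\pi$ was enlarged in passing to
$\Sigma^*$, then at least a third of this subpath is a regular arc. Then Lemma 5
shows that $\pi$ comes from a D-cell of perimeter at most $100w/\e$. But for such a
cell $|\p\Omega|<w$, so $\Omega$ has no cells by (F3). Hence $\pi$ was not
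enlarged, and Lemma 5 gives the assertion of (b). If $\Pi$ is an L- or H-cell,
Lemma 5 also shows that the contiguity arc on $q$ is shorter than the rank of
$\Pi$. Together with Lemma 2(a), this proves that $q$ is smooth in this case.

{\em Step 2: the new singular part.} The region $\Omega$ has contour
$a\rho bz^{-1}$ with $|z|\le21|\rho|$. In $\Omega^*$ the sections $a,b$ are very
tight and have no common edges. By Lemma 2(a), $a$ has at least $8|\rho|$ edges in
common with $z$. Since $z$ is geodesic, the same lemma shows that $a$ and $z$
coincide up to the last of them. So $z$ begins with $8|\rho|$ edges of $a$ and,
likewise, ends with $8|\rho|$ edges of $b$. The rest of $z$ has length at most
$5|\rho|$ and is the new singular part.

{\em Step 3: arcs of {\rm D}- and {\rm W}-cells are smooth.} Suppose that a subpath
$q_0$ of $q$ and a shorter path have the same ends and no common edges. By Step 1,
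$q_0=a'z'b'$, where $a',b'$ are regular and $z'$ is a nonempty subpath of the
singular part. Lemma 2(a) gives $|a'|,|b'|\le|q_0|/50+|z'|$, whence
$|a'|,|b'|<8|\rho|$. So $q_0$ lies in the geodesic $z$, a contradiction.

Now let $\pi$ be contiguous to $q$ with degree at least $\e$, along an arc of $q$
at least as long as the rank of $\Pi$. The singular part is negligible compared
with this arc. By Lemma 2(b), $\p\pi$ has a common subpath of length at least
$\e|\p\pi|/4$ with the regular part of $\Pi$. This contradicts Lemma 5, after
deleting the singular part of $\pi$ if necessary.

{\em Step 4: periodic sections.} Let $q$ be $A^{\pm1}$-periodic. A shortcut for a
subpath of length at most $\max(|A|,2)$ would bound an $|A|$-diagram, by (F3) and
(d). This contradicts the definition of periods (for $|A|=1$ the diagram has no
cells). Suppose that $\pi$ is contiguous to $q$ with degree at least $\e$, along an
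arc of $q$ of length $\ell\ge(1+\gamma)|A|$. Then $\ell-|A|\ge\gamma\ell/2$ and
$\ell\ge\e|\p\pi|/2$. By induction, both contiguity arcs are smooth in the
contiguity submap.

If $\pi$ is not an N-cell, then Lemma 2(b) applies with fewer than
$\gamma\ell/100$ exceptional edges. For an L- or H-cell it follows that $A$ is a
sheet word. For a D- or W-cell it follows that a word of length $\gamma\ell/10$
occurs twice in the regular part. Both are impossible.

So $\pi$ is an N-cell, and by Lemma 11 its period is $A$. By Lemma 1, we can cut
out of the contiguity submap a strip whose long sides contain about $4M^2$ periods
and whose short sides join phase vertices and have length at most $w|A|$. This
strip is an $|A|$-diagram by (F3) and (d). By Lemma 10, the two arcs read the same
power of $A$ in parallel, and a short side has label $Z\eq{|A|}A^kf$ with
$|k|\le w^4$. By (2), the relation $ZA^N=A^NZ$ has a diagram pasted from at most
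$N+2$ minimal $|A|$-diagrams of perimeter at most $M|A|$. Its cost is at most
$$
(N+2)\,2^{22M|A|}<2^{N|A|}-1 .
$$
If $q$ lies on an N-cell, this diagram replaces the two cells, contrary to
minimality. If $q$ lies on $\p\D$, we are in the exceptional case of (c).

{\em Step 5: conclusion.} We have shown that arcs of every cell $\Pi$ are smooth in
all submaps not containing $\Pi$. This gives (A2) and (A3). Here (F3) excludes a
short path going around the other side of $\Pi$, and (F2) and (F3) exclude
contiguity of $\Pi$ to itself with degree at least $\e$. Condition (A1) is clear,
so (a) holds.

For (d) we use induction on $\ell=|\p\D|$. If a subpath of the contour of length at
most $\ell/2$ is not geodesic in $\D^*$, cut the map into two maps of smaller
perimeter. Otherwise divide the contour into four nearly equal geodesic sections
and take a cell $\Pi$ from (F4). The rest of $\D$ consists of at most four
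contiguity submaps, at most four submaps between them, and the region $\Omega$ of
$\Pi$. All have perimeter less than $\ell$, by (F2) and (F3). So there are at most
$1+9\cdot10^{\ell-1}$ cells. Each has perimeter at most $2\ell$ and so cost at most
$2^{18\ell}$. This proves (d). Now Steps 1 and 4 apply to $\Gamma=\D^*$ and give
(b) and (c). \qed
\smallskip

By Lemma 6(d), any $2^R$ equalities $\eq{i}$ between words of length at most $R$
can be combined into one. We may therefore compute with such words as in a group
and use the corresponding ball of the Cayley graph, with its distance $d$ and
partial left multiplication. All elements used below have length at most
$C(Ni)^3$, well inside this ball. A {\em sheet} is a left coset of a sheet group,
together with the edges labelled by its letters. Its diameter is at most $2w^3$.

\begin{Lem}
$(a)$ Let $U\eq{i}V$, where $U,V$ are sheet words of length at most $R$. If they
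belong to the same sheet group, they are equal in it. If they belong to $H_\tau$
and $H_{\tau'}$, where $c=\{\tau,\tau'\}$ is a color, they represent the same
element of $L_c$. Otherwise both are trivial.

$(b)$ If $|u|\le i$, then $T^{-1}uT\eq{i}V$, where $|T|\le Mi^2$, $|V|\le M|u|$,
and $V$ is a sheet word or a word $B^jf$ with a period $B$, $|B|\le|u|$, and a
$B$-fixed $f$. Consequently, $u^N\eq{i+1}1$.
\end{Lem}

{\em Proof.} (a) Take a minimal diagram with both sections movable. They are
tight, so there are no cells by (F4), and the new words coincide letter by letter.

(b) This follows from the definition of periods by induction on $|u|$, and from
(2). \qed

\begin{Lem}
Let $g\ne1$, and let $Y,Y'$ be disjoint $g$-invariant subgraphs. Let $t$ be a
shortest path between them, from $y\in Y$ to $y'\in Y'$. Let $s\subset Y$ and
$s'\subset Y'$ be reduced paths from $y$ to $gy$ and from $y'$ to $gy'$, and let
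$\D$ be a minimal $i$-diagram with sections $s,gt,s'^{-1},t^{-1}$. Then an edge of
$t$ lies in a $g$-invariant sheet, or some cell of $\D^*$ has degree at least
$0.52$ to one of $s,s'$, or degree at least $0.46$ to both.
\end{Lem}

{\em Proof.} If there were no cells, then $t=gt$ and $g=1$. Take a cell $\Pi$ from
(F4), and suppose that it has neither of the last two properties. Discard its
contiguity submaps of degree less than $10^{-4}$. The remaining degrees to $t$ and
$gt$ sum to more than $0.019$. Neighbouring ends of consecutive contiguity arcs on
the contour are within $\delta=10^{-3}|\p\Pi|$ of each other.

Parametrize $t$ and $gt$ by the distance from $Y$. Suppose that only one of them
carries an arc. If $s$ and $s'$ both carry arcs, then $|t|\le\delta$. If only one
of $s,s'$ does, then both ends of our arc are within $\delta$ of it. If neither
does, the two ends are within $\delta$ of each other. Each case contradicts the
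length of the arc. So $t$ and $gt$ both carry arcs. The parameters of their ends on
the side of $Y$ differ by at most $\delta$, since these ends are close to each other
or are both close to $Y$. The same holds on the side of $Y'$. Hence there is a
subpath $t_0$ of $t$ with $|t_0|\ge0.007|\p\Pi|$ such that $t_0$ and $gt_0$ lie on
the two arcs. They run along $\p\Pi$ in opposite directions.

If $\Pi$ is an N-cell with period $B$, use Lemma 1 to cut out two strips of about
$4M^2$ periods along corresponding parts of $t_0$ and $gt_0$. Pasting them together,
we get a contradiction to Lemma 10(b) for $B$. In the other cases, Lemmas 2(b) and
6 give an edge $e$ of $t_0$ such that $e$ and $(ge)^{-1}$ both lie on $\p\Pi$,
outside its singular part. This is impossible for D- and W-cells. So $\p\Pi$ lies in
a sheet, which contains $e$ and $ge$ and is therefore $g$-invariant. \qed

\begin{Lem}
Let $g\ne1$.

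$(a)$ Any two $g$-invariant sheets are joined by a sequence of distinct
$g$-invariant sheets in which consecutive ones have a common vertex. For a small
presentation the sequence has one term. For the large one, there is a chain for
$x^{-1}gx$ that leads from the first common vertex $x$ to the last.

$(b)$ Suppose that $g^N=1$, and let $Y$ be the orbit of a path $u$ from a vertex $x$
to $gx$. If $g$ preserves a sheet, then some $g$-invariant sheet is within $40|u|$
of $Y$. If not, then $Y$ is within $40(|u|+|u'|)$ of the orbit of any other such
path $u'$.
\end{Lem}

{\em Proof.} (a) If the sheets are disjoint, apply Lemma 8 with movable $s,s'$.
These are tight, so an edge of $t$ lies in an invariant sheet. Induction on the
distance gives a sequence with at most $|t|+2$ terms. The remaining claims follow
from Lemma 7(a) and (1).

(b) Let $Y'$ be a nearest invariant sheet, with movable $s'$, in the first case,
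and the orbit of $u'$ in the second. We use induction on $|u|$, or on $|u|+|u'|$,
and may assume that these paths are cyclically reduced and $Y\cap Y'=\emptyset$.
In Lemma 8 take for $s$, and for $s'$ in the second case, cyclic shifts of $u$ and
$u'$. The first alternative of that lemma is impossible. If a cell $\Pi$ has degree
at least $0.46$ to both $s$ and $s'$, then $|t|\le|\p\Pi|\le3|u|$. If it has degree
at least $0.52$ to $s$, say, lead $s$ around $\Pi$. This shortens $s$ by at least
$0.03|\p\Pi|$ and moves its orbit by at most $|\p\Pi|$, so induction applies. \qed
\smallskip

In the next lemma $A$ may be replaced by $A^{-1}$.

\begin{Lem}
Let $A$ be a period of length $i$ and $Z_1UZ_2\eq{i}V$, where $|Z_1|,|Z_2|\le wi$,
the word $U$ is a prefix of a power of $A$, and $|U|\le5M^2i$.

$(a)$ If $|U|\ge M^2i$ and $V$ is a prefix of a power of $A$, then
$Z_1\eq{i}A^kf$, where $f$ is $A$-fixed and $|k|\le w^4$.

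$(b)$ If $|U|\ge3M^2i$, then $V$ is not $A^{-1}$-periodic.
\end{Lem}

{\em Proof.} Let $\lambda$ be the line through $1$ labelled by powers of $A$. Its
segments are smooth in minimal $i$-diagrams by Lemma 6(c).

(a) By Lemma 1, there is a segment $\sigma$ of $\lambda$ with
$|\sigma|\ge0.99M^2i$ whose ends $x,y$ are taken by $Z_1$ to within $\alpha i$ of
$\lambda$. Choose $k$ so that $g=A^{-k}Z_1$ satisfies $d(x,gx)\le0.51i$. It
suffices to show that $g$ equals an $A$-fixed word, because the bound on $k$ then
follows from (F3). So let $g\ne1$. By Lemma 7(b), $g^N=1$.

Let $y'\in\lambda$ be within $\alpha i$ of $gy$. The vertices $y,y'$ lie on the same
side of $x$, and $|d(x,y)-d(x,y')|<i$. By Lemma 1, the one that comes first on
$\lambda$ is within $Ci$ of a geodesic from $x$ to the other. Hence
$d(y,gy)\le Ci$.

Suppose that $g$ preserves no sheet. By Lemma 7(b), it is conjugate to a word
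$B^jf$ of length at most $Mi$, where $|B|\le0.51i$. By Lemma 9(b) and (2), both $x$
and $y$ are within $50Mi$ of phase vertices of one $B$-periodic line. Thus the label
of $\sigma$ equals $T_1B^rT_2$ with $|T_1|,|T_2|\le50Mi$. Choose $r$ in its class
modulo $N$, and a diagram for this equality, so that the cost cannot be lowered by
$1$ or more. Then both periodic sections are smooth by Lemma 6(c). Since
$0.99M^2i>i+1.1M^2|B|+100wMi$, this contradicts Lemma 11.

So $g$ preserves a sheet. By Lemma 9(b), there are invariant sheets within $Ci$ of
$x$ and of $y$. They are far apart by (F3). For a small presentation this
contradicts Lemma 9(a). For the large one, that lemma gives a chain $E$ for a
conjugate of $g$ whose ends are within $Ci+2w^3$ of $x$ and $y$. Take a minimal
diagram between $\sigma$ and $E$, with $E$ movable. By Lemmas 6(b) and 2(b), $E$ and
$\sigma$ have a common subpath containing $A^4$. By Lemma 3, $g$ is conjugate by a
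power of $A$ to an $A$-fixed word, and so equals an $A$-fixed word.

(b) Suppose the contrary. Choose $x$ near the middle of $U$ and $g=A^{-k}Z_1$ with
$d(x,gx)\le0.51i$, as above. By Lemma 1 and (F3), $g$ takes the vertices of
$\lambda$ up to $1.4M^2i$ from $x$ to within $Ci$ of vertices at almost the same
distance on the other side of $x$. So (a) applies to $g^2$ and gives $g^2=A^jf$.
Since $g^N=1$, it follows from (2) that $A^{jN}=1$, and $j=0$ by (F3). As $N$ is odd,
$g=f^{(N+1)/2}$. Hence $g$ moves every vertex of $\lambda$ by at most $Mi$, a
contradiction. \qed

\begin{Lem}
Let $A,B$ be periods, where $B$ is earlier than $A$. Let $\Gamma=\Sigma^*$, where
$\Sigma$ and its subdiagrams satisfy $(a)$ and $(d)$ of Lemma $6$. Suppose that
$\p\Gamma=p_1q_1p_2q_2$, where $q_1$ is $A^{\pm1}$-periodic and $q_2$ is
$B^{\pm1}$-periodic, and they are smooth of ranks $|A|$ and $|B|$. Then
$$
|q_1|<|A|+1.1M^2|B|+w(|p_1|+|p_2|) .
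$$
\end{Lem}

{\em Proof.} We use Lemma 10 only for $B$, so the references above are not
circular. Suppose that the inequality fails. By Lemma 1 and (F3), every vertex of
$q_1$ farther than $C(|p_1|+|p_2|+|B|)$ from its ends is joined to a phase vertex of
$q_2$ by a path of length at most $w|B|/2$. In this range choose a subpath of length
about $1.05M^2|B|$ and its shift by $|A|$. They have the same label. Join their ends
to $q_2$, and let $Z,Z'$ be the labels of the paths from the two initial vertices.
The two resulting strips are $|B|$-diagrams by (F3) and Lemma 6(d). Pasting them
together and applying Lemma 10(a), we get $Z'^{-1}Z\eq{|B|}B^kf$ with $|k|\le w^4$.
The strip between the two initial vertices gives $Z^{-1}A_1Z'\eq{|A|}B^j$, where
$A_1$ is a cyclic shift of $A^{\pm1}$ and $|B^j|\le2w|A|$. Therefore
$Z^{-1}A_1Z\eq{|A|}B^{j+k}f$, contrary to the definition of the period $A$. \qed
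\smallskip

The induction is complete, and we can prove Lemma A. Every consequence of the
relators holds in the sense of $\eq{i}$ for all large $i$. By Lemma 7, the group
given by either presentation has exponent $N$ and contains its sheet groups. This
gives (b). It also shows that a small presentation defines $P_\tau$ and that the
$L_c$ embed in $P_\tau$. If $1\ne l\in L_c$ and $p^{-1}lp\in L_{c'}$, then the sheets
$L_c$ and $pL_{c'}$ are $l$-invariant, so they coincide by Lemma 9(a). Finally, by
(F3) and Lemma 6(d), a minimal diagram of perimeter at most $w^3$ over a small
presentation has no N-cells and has at most $10^{w^3}$ cells, each of cost at most
$3w^3$. Its cost is less than $\Lambda$. Lemma A is proved. \qed

\section{Proofs of Proposition, Theorem and Corollaries}

We begin with Proposition, whose proof does not depend on Sects.~2 and 3. We use
two results for large odd $n$. By \cite[Theorem 1.1]{O19}, a finitely generated
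recursively presented group of exponent $n$ embeds in a quotient of some $B(k,n)$ by
finitely many relations. The second result is the theorem of \cite{I02b}. Let
$\mathcal G$ be an HNN-extension, with finitely many stable letters, of a group $Q$ of
exponent $n$. For $A\in\mathcal G$ let $\mathcal F(A)$ be the largest subgroup of $Q$
normalized by $A$. Suppose that the following holds for every $A$ not conjugate into
$Q$: the subgroup of the holomorph of $\mathcal F(A)$ generated by $\mathcal F(A)$ and
conjugation by $A$ has exponent $n$, and if $A^{-j}qA^j\in Q$ for
$0\le j\le2^{-16}n$, then $q\in\mathcal F(A)$. Then $Q$ embeds in
$\mathcal G/\mathcal G^n$.

First we certify a basis of $B(k,n)$ in a group of exponent $n$. Let $D=B(k+1,n)$
have basis $a_0,\dots,a_k$. Let $\varphi_1,\dots,\varphi_{2k+1}$ be the endomorphisms
that fix $a_1,\dots,a_k$ and send $a_0$ to $1$ or to one of $a_0a_r^{\pm1}$, $r\ge1$.
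Put
$$
Q=D\times\prod_j(D_j'\times D_j'') ,
$$
where all factors are copies of $D$. Let $\mathcal G$ be the HNN-extension whose
stable letters conjugate $D$ to each $D_j'$, to each $D_j''$, and to each graph
$\{(y,\varphi_j(y))\}\le D_j'\times D_j''$. Consider the finitely many relations that
describe these conjugations on generators and say that the generators of $D_j'$ and
$D_j''$ commute. They allow us to derive $\varphi_j(r)=1$ from any relation $r=1$ in
$a_0,\dots,a_k$. Adding $a_0^n=1$, we derive $u^n=1$ for all words $u$ in
$a_1,\dots,a_k$. So it suffices to embed $Q$ in $\mathcal G/\mathcal G^n$.

All associated subgroups are parametrized by $D$. If an element of $Q$ conjugates an
element with parameter $y\ne1$ of one of them into one of them, then the new parameter
is $d^{-1}yd$, where $d$ is a coordinate of the conjugating element. For $y\ne1$ this
happens always, or never, or exactly when $\varphi_j(y)\in Z$ for some fixed $j$ and
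some trivial or maximal cyclic subgroup $Z$. Let $A\notin Q$ be a reduced word.
Parametrize the elements $q\in Q$ with $A^{-1}qA\in Q$ by means of the first stable
letter of $A$. By Britton's lemma, the condition that $A^{-1}qA$ lies in $Q$ and again
has a parameter is a finite conjunction of conditions as above. The new parameter is
$d^{-1}yd$, with $d$ depending only on $A$. If $\varphi_j(y)$ and
$\varphi_j(d^{-1}yd)$ lie in $Z$, then $\varphi_j(y)=1$ or $\varphi_j(d)\in Z$, and so
all $\varphi_j(d^{-r}yd^r)$ lie in $Z$. Thus $A^{-r}qA^r\in Q$ for $r\le3$ implies
$q\in\mathcal F(A)$. Also, $A$ acts on $\mathcal F(A)$ as an element of $D$, so the
condition on the holomorph holds. Hence $Q$ embeds in
$J_0=\mathcal G/\mathcal G^n$.

Next we use a familiar wreath product device. Let a tuple $a$ be certified in a group
$J$, and let $\psi\colon\langle a\rangle\to E$ be a homomorphism. Define
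$\phi\in E^J$ by $\phi(ty)=\psi(y)$, where $y\in\langle a\rangle$ and $t$ runs over a
left transversal. In $E\wr J$ the constants commute with $J$, and
$$
\phi^{-1}a_r\phi=a_r\psi(a_r) .
$$
So finitely many relations imply that the constants $\psi(a_r)$ satisfy all relations
of $a$.

Embed $P$ in a quotient $E$ of $B(k,n)$ by finitely many relations. The device,
applied to $J_0$ and $B(k,n)\to E$, shows that the generators of $E$ are certified in
the group $J=E\wr J_0$ of exponent $n^2$. Hence so are the generators of $P$. Applying
the device to $J$ and the identity map of $P$, we obtain Proposition. \qed
\smallskip

Now we prove Theorem. Let $\widetilde K$ be generated by the tuples $S_\tau$,
$\tau\ne0$, where the two copies of the basis of each $L_c$ are identified. These
generators include $X$. The defining relators are the finitely many relators that
certify the groups $P_\tau$, the words $aW_a$ for $a\in\bigcup S_\tau$, and $b_1^N$.
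This group is finitely presented and is generated by $b_1,b_2$.

All relations of every $P_\tau$ hold in $\widetilde K$. So the contour of every face of
every disc is trivial in $\widetilde K$, and hence so are all the words $v$ and
$\omega$. Therefore $\widetilde K$ has exponent $N$, and $g_j\mapsto W_{2j}^{-1}$ defines
a homomorphism $G\to\widetilde K$. By Lemma A(b), the defining relations of
$\widetilde K$ hold in $K$. In view of the relators (W), the composition
$G\to\widetilde K\to K$ is the natural map, which is injective by Lemma A(b). Theorem is
proved. \qed
\smallskip

To prove Corollary 1, apply Theorem to a recursively presented group of odd exponent $e$
with $N=eN_0$. Conversely, finitely generated subgroups of finitely presented groups are
recursively presented. \qed
\smallskip

To prove Corollary 2, enumerate all recursively enumerable sets of words in countably
many letters, and add all $N$th powers to each set. The direct sum of the groups so
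presented is recursively presented and has exponent $N$, so Theorem applies to it. Next,
let $G$ be the abelian group of exponent $N$ with generators $g_j$ and relations $g_j=1$
for $j\in I$, where $I$ is recursively enumerable and not recursive. In the corresponding
group $\widetilde K$ we have $W_{2j}=1$ if and only if $j\in I$. So $\widetilde K$ has
unsolvable word problem, and so does every finitely generated group containing it. \qed

\end{document}
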